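# Universality of the tacnode process for non-colliding Brownian bridges with arbitrary boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take two families of non-colliding Brownian bridges with arbitrary bounded starting and ending configurations. Suppose that their limit shapes touch with non-zero curvatures, and let $k$ paths pass from one family to the other. We prove that the paths near the contact point converge to a line ensemble depending only on the curvature ratio, the rescaled gap and $k$. We characterize this ensemble by its Gibbs property. For $k=0$ it is a pair of independent Airy line ensembles conditioned not to meet, and its point process is the tacnode process of Ferrari and Vető. The main step is an explicit formula for the edge of a single family with arbitrary boundary data, and a proof that the Airy line ensemble appears wherever this edge is curved.

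## 1. Introduction and results

### 1.1 Previous work

The tacnode process was found in exactly solvable models. Adler, Ferrari and van Moerbeke [AFvM] obtained it from random walks. Delvaux, Kuijlaars and Zhang [DKZ], Johansson [J2], and Ferrari and Vető [FV] obtained it from Brownian bridges with two starting and two ending points. It also occurs in the double Aztec diamond [AJvM] and on the circle [LW]. Buckingham and Liechty [BL] found a variant on the circle in which $k$ particles change sides. Universality has been expected since [J2], but to my knowledge every known convergence result concerns a specific solvable configuration.

For general boundary data, even the ordinary edge is only partly understood. When all paths end at one point, the model is a deformed GUE and Airy limits are known; see [CP, R]. With general data at both ends, the best result I know is due to Huang [H]. He proves fixed-time convergence to the Airy point process under the following assumptions:

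- the terminal density is analytic and supported on one interval, with square-root edges;
- the associated complex Burgers solution extends beyond the final time;
- the data approximate their limits at a prescribed rate, without outliers.

Bulk statistics for smooth data are treated in [AH2]. In this paper the boundary data need no regularity.

### 1.2 One family

A *family* consists of $N=N_n$ Brownian bridges $h_1>\dots>h_N$ on $(0,1)$, of variance $1/n$, conditioned not to collide. They start at $a_1\ge\dots\ge a_N$ and end at $b_1\ge\dots\ge b_N$. These points depend on $n$, are uniformly bounded, and may coincide. We assume $N/n\to\alpha\in(0,\infty)$ and write $\operatorname{tr}=n^{-1}\operatorname{Tr}$.

Let $A=\operatorname{diag}(a)$ and $B=U\operatorname{diag}(b)U^*$, where $U$ has density proportional to $e^{n\operatorname{Tr}AB}$ with respect to Haar measure on $U(N)$. Put
$$\pi_n=\frac1n\sum_{i,j}\mathbb E|U_{ij}|^2\,\delta_{(a_i,b_j)},\qquad 
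\Phi_n(x,y)=\int\frac{\pi_n(da,db)}{(x-a)(y-b)}=\mathbb E\operatorname{tr}\big[(x-A)^{-1}(y-B)^{-1}\big].$$
For distinct points, Morozov's formula [E] makes this explicit:
$$1-\Phi_n(x,y)=\det\Big[e^{na_ib_j}\Big(1-\frac1{n(x-a_i)(y-b_j)}\Big)\Big]\Big/\det\big[e^{na_ib_j}\big].$$
Define
$$\mathcal K_n=\{(x,y):x>a_1,\ y>b_1,\ \Phi_n(x,y)<1\},\qquad \gamma_n(t)=\inf_{(x,y)\in\mathcal K_n}\big[(1-t)x+ty\big].$$
We assume that $\pi_n\to\pi$ weakly, $a_1\to a_*$ and $b_1\to b_*$. This always holds along a subsequence. Define $\Phi,\mathcal K,\gamma$ from $\pi,a_*,b_*$ in the same way.

Let $\mathcal A=(\mathcal A_1>\mathcal A_2>\cdots)$ be the parabolic Airy line ensemble, normalized so that $\mathcal A(\tau)+\tau^2$ is stationary. Convergence of line ensembles means convergence in law, uniformly on compact sets of indices and times.

**Theorem 1 (the edge).**

(a) $\sup_{t\in[0,1]}|h_1(t)-\gamma(t)|\to0$ in probability.

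(b) Let $t\in(0,1)$. Either $\gamma$ is affine on $[0,t]$ or on $[t,1]$, or else $\gamma$ is analytic near $t$ with $\gamma''(t)<0$. In the last case we call $t$ *curved*, and $\gamma_n\to\gamma$ near $t$ with all derivatives. If a positive fraction of the paths start at $a_1$ and a positive fraction end at $b_1$, then every $t$ is curved.

(c) Let $t$ be curved and let $t_n\to t$. Put $\kappa=-\gamma''(t)$, $\beta=(2\kappa)^{1/3}$ and $s_n=2\beta^{-2}n^{-1/3}$. Then
$$L^n_i(\tau)=\beta n^{2/3}\big[h_i(t_n+s_n\tau)-\gamma_n(t_n)-\gamma_n'(t_n)s_n\tau\big]$$
converges to $\mathcal A$.

In particular, (c) holds along the whole upper edge for any fixed numbers of starting and ending points that each carry a positive fraction of the paths.

### 1.3 The tacnode

Call a line ensemble *Gibbs* if it is strictly ordered and has the Brownian Gibbs property with variance 2 [CH]. That is, given everything else, finitely many consecutive curves on a bounded interval are Brownian bridges conditioned to avoid each other and the two neighbouring curves, which we call the *floor* and the *ceiling*.

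For $\lambda>0$ and $\sigma\in\mathbb R$ set
$$p_j(\tau)=\begin{cases}-\sigma-\tau^2-(3\pi|j|/2)^{2/3},& j\le0,\\ \sqrt\lambda\,(\sigma+\tau^2)+\lambda^{-1/6}(3\pi j/2)^{2/3},& j\ge1.\end{cases}$$
Write $\|f\|_\tau=\sup_{[\tau,\tau+1]}|f|$.

**Theorem 2 (characterization).** For each $\lambda>0$, $\sigma\in\mathbb R$ and $k\in\mathbb Z$ there is exactly one law $\mathcal T^{\lambda,\sigma,k}$ of a Gibbs ensemble $(X_j)_{j\in\mathbb Z}$ on $\mathbb R$, increasing in $j$, with the following two properties.

**(R)** For each $\varepsilon>0$, $\ \sup_\tau\mathbb P\big(\sup_{|j|\ge J}\|X_j-p_j\|_\tau>\varepsilon\big)\to0$ as $J\to\infty$.

**(Q)** For each $j$, the families $\{\|X_j-p_j\|_\tau\}_{\tau\le0}$ and $\{\|X_j-p_{j+k}\|_\tau\}_{\tau\ge0}$ are tight.

Now take a lower family with upper edge $\gamma_n^-\to\gamma^-$. Take also an upper family, whose reflection satisfies our assumptions, with lower edge $\gamma^+_n\to\gamma^+$. Assume that $\gamma^-$ and $\gamma^+$ are tangent at some $t_*\in(0,1)$, and that $\kappa^\pm=|(\gamma^\pm)''(t_*)|>0$. Let $t_n\to t_*$ be the time at which $\gamma_n^-$ and $\gamma_n^+$ have the same slope $v_n$. Put
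$$\lambda=(\kappa^+/\kappa^-)^2,\qquad \beta=(2\kappa^-)^{1/3},\qquad s_n=2\beta^{-2}n^{-1/3},$$
and assume the critical scaling
$$\frac{\beta n^{2/3}}{1+\sqrt\lambda}\big(\gamma_n^+(t_n)-\gamma_n^-(t_n)\big)\to\sigma\in\mathbb R.$$
Any value of $\sigma$ can be reached by translating the upper family by $o(1)$.

Fix $k\in\mathbb Z$. If $k>0$, move any $k$ end points of the lower family to arbitrary positions at or above the lowest end point of the upper family. If $k<0$, do the mirror operation. Then condition **all** the bridges not to collide. Label them $\mathsf h_j$ in increasing order, with $j\le0$ for those that start in the lower family, and set
$$X^n_j(\tau)=\beta n^{2/3}\big[\mathsf h_j(t_n+s_n\tau)-\gamma_n^-(t_n)-v_ns_n\tau\big]-\sigma .$$

**Theorem 3 (tacnode universality).**

(a) $X^n$ converges to $\mathcal T^{\lambda,\sigma,k}$.

(b) Let $\mathcal A'$ be an independent copy of $\mathcal A$. Then $\mathcal T^{\lambda,\sigma,0}$ is the law of
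$$X_{1-i}(\tau)=\mathcal A_i(\tau)-\sigma,\qquad X_i(\tau)=\sqrt\lambda\,\sigma-\lambda^{-1/6}\mathcal A_i'(\lambda^{1/3}\tau)\qquad(i\ge1)\tag{1}$$
conditioned on $X_0<X_1$ everywhere. This event has probability $F_{\rm GUE}\big(\lambda^{1/6}(1+\sqrt\lambda)^{2/3}\sigma\big)$, where $F_{\rm GUE}$ is the Tracy–Widom distribution function.

(c) The multi-time point process of $\mathcal T^{\lambda,\sigma,0}$ is the asymmetric tacnode process of [FV] with parameters $\lambda,\sigma$.

**Scope.** No convergence rate is assumed for the data, so the centering must depend on $n$. I do not estimate $\gamma_n-\gamma$. For $k\ne0$ I do not compute a kernel. I expect, but do not prove, that $\mathcal T^{1,\sigma,k}$ gives the process of [BL].

**Method.** At a fixed time, the paths are the eigenvalues of $M+W$, where $M=(1-t)A+tB$ and $W$ is a GUE matrix. The difficulty is that $A$ and $B$ are strongly dependent, so the spectrum of $M$ is unknown. We show that $-\log(1-\Phi_n)$ is, up to $O(n^{-2})$, an integral of the mean squared resolvent along a space-time line. Inverting this Radon-type transform gives the mean Stieltjes transform up to $O(n^{-2})$. That precision is enough to exclude outliers of $M$ and to locate the edge. The remaining arguments use the Gibbs property.

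## 2. Standard tools

**(F1) Matrix model** (compare [G]). Let $W_t$ be a Hermitian Brownian bridge from $0$ to $0$, independent of $B$, with $\mathbb E|(W_t)_{ij}|^2=t(1-t)/n$. The family is the eigenvalue process of
$$H_t=(1-t)A+tB+W_t .$$
Indeed, $H$ is Hermitian Brownian motion started at $A$ and conditioned on its spectrum at time 1. Dyson's Brownian motion is a Doob transform of Brownian motion killed at collisions, so the two have the same bridges. Coinciding points are covered by continuity.

We have $\mathbb E\|H_t-H_s\|\le C|t-s|^{1/2}$. Given $(H_u)_{u\le r}$, the matrix $B$ has density proportional to $e^{n\operatorname{Tr}(H_rB)/(1-r)}$ on its orbit.

**(F2) Monotonicity** [CH]. Non-colliding bridges are stochastically increasing in their endpoints, floor and ceiling. The coupling comes from Glauber dynamics with common randomness. It is therefore simultaneous for several boundary data and commutes with vertical translations. Hence, if two sets of boundary data differ by at most $\varepsilon$, the ensembles can be coupled to differ by at most $\varepsilon$.

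It also follows that $t\mapsto\mathbb E[h_1(t)+\dots+h_j(t)]$ is concave. On any interval the top $j$ paths dominate $j$ non-colliding bridges with no floor, and by (F1) the sum of those has affine mean.

**(F3) Concentration.** Let $\mathcal F$ be a real functional of the paths, Lipschitz in the uniform norm. Suppose $|\mathcal F(h+\phi)-\mathcal F(h)|\le\Lambda(\sum_i\int\phi_i'^2)^{1/2}$ for all $\phi$ vanishing at $0$ and $1$. Then
$$\mathbb Ee^{s(\mathcal F-\mathbb E\mathcal F)}\le e^{s^2\Lambda^2/(2n)}.$$
Non-collision is a convex constraint, so by Prékopa's theorem the finite-dimensional laws are log-concave relative to the Gaussian ones. The bound follows from the Bakry–Émery criterion and Herbst's argument [BGL], applied to piecewise linear interpolations. Wu [W] used log-concavity for line ensembles in this spirit.

We use two consequences. First, $\operatorname{Var}\operatorname{tr}f(H_t)\le C\|f\|_{\rm Lip}^2n^{-2}$. Second, $h_i-\mathbb Eh_i$ has sub-Gaussian increments with variance parameter $|t-s|/n$. By chaining, for each $\varepsilon>0$,
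$$\mathbb P\big(\sup_t|h_1(t)-\mathbb Eh_1(t)|>\varepsilon\big)\le Ce^{-cn}.\tag{2}$$

**(F4) The Airy line ensemble.**

(i) (Aggarwal–Huang [AH].) Let $L_1>L_2>\cdots$ be Gibbs on $\mathbb R$. Suppose that for each $\varepsilon>0$ there is $C$ such that $\mathbb P(|L_1(\tau)+\tau^2|\le\varepsilon\tau^2+C)\ge1-\varepsilon$ for every $\tau$. Then $L$ has the law of $\mathcal A$ plus an independent random affine function.

(ii) (Dauvergne–Virág [DV, Theorem 1.6].) Almost surely, $\mathcal A_i(\tau)+\tau^2+(3\pi i/2)^{2/3}\to0$ as $i\to\infty$, locally uniformly in $\tau$.

(iii) The variable $(1+\lambda^{-1/2})^{-1/3}\sup_\tau[\mathcal A_1(\tau)+\lambda^{-1/6}\mathcal A_1'(\lambda^{1/3}\tau)]$ has distribution function $F_{\rm GUE}$. This is the metric composition law [DOV] for time intervals of lengths $1$ and $\lambda^{-1/2}$.

## 3. The edge and the Stieltjes transform

### 3.1 Proof of Theorem 1(b)

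On the quadrant $x>a_*$, $y>b_*$, the function $\Phi$ has negative partial derivatives and positive definite Hessian. Hence $\mathcal K$ is open, convex, and stable under increasing $x$ or $y$. The function $\gamma$ is concave, with $\gamma(0)=a_*$ and $\gamma(1)=b_*$.

For $t\in(0,1)$ the infimum is attained at a point $(x,y)\in\overline{\mathcal K}$. The line from $(0,x)$ to $(1,y)$ lies above $\gamma$ and touches it at $t$. If $x=a_*$, then $\gamma$ is affine on $[0,t]$. If $y=b_*$, it is affine on $[t,1]$. Neither case occurs if the marginals of $\pi$ have atoms at $a_*$ and $b_*$, because $\Phi$ then blows up at the boundary of the quadrant.

Suppose that $x>a_*$ and $y>b_*$. Describe a line by its height $z$ at time $t$ and its slope $v$, and put
$$P(z,v)=1-\Phi\big(z-tv,\ z+(1-t)v\big).$$
At the minimizer, $P=P_v=0$, $P_z>0$ and $P_{vv}<0$. Conversely, by convexity, a solution of $P=P_v=0$ is a minimizer.

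The implicit function theorem shows that $\gamma$ is analytic near $t$. Differentiating the two equations, and using $\partial_tP=-vP_z$, gives
$$\gamma'=v,\qquad\gamma''=P_z/P_{vv}<0.\tag{3}$$
Since $\Phi_n\to\Phi$ uniformly on a complex neighbourhood of $(x,y)$, the same argument gives $\gamma_n\to\gamma$ near $t$ with all derivatives. ∎

### 3.2 An identity along lines

By (F1) and (F2), the functions $\mathbb Eh_1$ are equicontinuous and concave. Until Theorem 1(a) is proved, we work along a subsequence on which they converge uniformly to a function $\Gamma$.

**Lemma 4.** Let $\delta>0$, and let $\ell(r)=(1-r)x+ry$, with $x,y\in\mathbb C$, satisfy $\operatorname{Re}\ell\ge\Gamma+2\delta$ on $[0,1]$. Put $\hat h_i=\min(h_i,\operatorname{Re}\ell-\delta)$ and
$$I(\ell)=\frac1n\sum_i\int_0^1\frac{dr}{(\ell(r)-\hat h_i(r))^2}.$$
Then, uniformly over such lines,
$$1-\Phi_n(x,y)=\mathbb Ee^{-I(\ell)}+O(e^{-cn}).$$

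*Proof.* Let $\vartheta$ be the first time at which $h_1\ge\operatorname{Re}\ell-\delta$, with $\vartheta=1$ if there is none. By (2), $\mathbb P(\vartheta<1)\le Ce^{-cn}$. For $r\le\vartheta$ put
$$R=R_r=(\ell(r)-H_r)^{-1},\qquad V=(y-B)^{-1},\qquad Y_r=1-(1-r)\operatorname{tr}(RV).$$
Both resolvents have norm at most $1/\delta$.

Given $B$, we have $dH=\frac{B-H}{1-r}dr+d\mathsf W$ for a Hermitian Brownian motion $\mathsf W$. So $\ell-H$ has drift $(V^{-1}-R^{-1})/(1-r)$. By Itô's formula, $R$ has drift $(R-RV^{-1}R)/(1-r)+\operatorname{tr}(R)R^2$. The drift of $Y$ is therefore
$$D=\operatorname{tr}(RV^{-1}RV)-(1-r)\operatorname{tr}(R)\operatorname{tr}(R^2V).$$
Since $[V^{-1},R]=R[H,B]R$,
$$\operatorname{tr}(RV^{-1}RV)=\operatorname{tr}(R^2)+\operatorname{tr}\big([H,B]RVR^2\big).$$

Let $\mathbb E_r$ denote expectation given $(H_u)_{u\le r}$. Integrate by parts on the orbit of $B$ along the vector field $B\mapsto[e_{ij},B]$, where $e_{ij}$ is a matrix unit. This field is a complex linear combination of infinitesimal unitary conjugations. It differentiates $V$ to $[e_{ij},V]$, and the log-density in (F1) to $n[B,H]_{ji}/(1-r)$. Apply it to $(RVR^2)_{ij}$ and sum over $i,j$. The result is
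$$\mathbb E_r\operatorname{tr}\big([H,B]RVR^2\big)=(1-r)\,\mathbb E_r\big[\operatorname{tr}(R)\operatorname{tr}(VR^2)-\operatorname{tr}(RV)\operatorname{tr}(R^2)\big].$$
Combining the last three displays gives $\mathbb E_r[D-\operatorname{tr}(R^2)Y_r]=0$ on $\{r<\vartheta\}$.

Thus the bounded process $Y_r\exp(-\int_0^r\operatorname{tr}R_u^2\,du)$, stopped at $\vartheta$, has constant expectation. At time $0$ this expectation is $1-\Phi_n(x,y)$. On $\{\vartheta=1\}$ the final value is $e^{-I(\ell)}$. ∎

For a real line strictly above $\Gamma$, the lemma gives $\Phi(x,y)<1$, so $(x,y)\in\mathcal K$. The concave function $\Gamma$ is the infimum of such lines. Hence
$$\Gamma\ge\gamma.\tag{4}$$

### 3.3 Inversion

Let $t_n\to t\in(0,1)$, and define $P_n$ as $P$ above, using $\Phi_n$ and $t_n$. For $\operatorname{Re}z>\gamma_n(t_n)$, choose a real $v_0$ such that $(\operatorname{Re}z-t_nv_0,\operatorname{Re}z+(1-t_n)v_0)\in\mathcal K_n$, and set
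$$F_n(z)=-\frac1{2\pi}\int_{\mathbb R}\log P_n(z,v_0+i\eta)\,d\eta.\tag{5}$$
The principal logarithm is defined because $|\Phi_n(x,y)|\le\Phi_n(\operatorname{Re}x,\operatorname{Re}y)<1$. The integrand is $O(\eta^{-2})$ at infinity.

The admissible values of $v_0$ form an interval, so by Cauchy's theorem $F_n$ does not depend on the choice. It is analytic, and real for real $z$. It converges locally uniformly on $\{\operatorname{Re}z>\gamma(t)\}$ to the function $F$ defined in the same way from $P$.

**Proposition 5.** Locally uniformly for non-real $z$ with $\operatorname{Re}z>\Gamma(t)$,
$$\mathbb E\operatorname{tr}(z-H_{t_n})^{-1}=F_n(z)+O(n^{-2}).$$

*Proof.* Let $v_0$ be the slope of a supporting line of $\Gamma$ at $t$. Put $\ell_\eta(r)=z+(r-t_n)(v_0+i\eta)$ and $I_\eta=I(\ell_\eta)$. For large $n$, Lemma 4 applies to all these lines with one $\delta$, and $v_0$ is admissible in (5). The truncated paths $\hat h_i$ do not depend on $\eta$.

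We have $|\ell_\eta(r)-\hat h_i(r)|^2\ge\delta^2+(\operatorname{Im}z+(r-t_n)\eta)^2$. Together with (F3), this gives
$$|I_\eta|\le\frac C{1+|\eta|},\qquad \mathbb E|I_\eta-\mathbb EI_\eta|^2\le\frac C{n^2(1+|\eta|)^2}.$$
Let $\Lambda=n^4$. For $|\eta|\le\Lambda$, Lemma 4 yields
$$\log P_n(z,v_0+i\eta)=-\mathbb EI_\eta+O\big(n^{-2}(1+|\eta|)^{-2}\big).$$
No multiple of $2\pi i$ appears, since both sides are continuous in $\eta$ and small at $\eta=\Lambda$. The range $|\eta|>\Lambda$ contributes $O(1/\Lambda)$ to (5). Hence
$$F_n(z)=\frac1{2\pi}\int_{-\Lambda}^\Lambda\mathbb EI_\eta\,d\eta+O(n^{-2}).$$

Put $c_i(r)=\ell_0(r)-\hat h_i(r)$. Integrating in $\eta$, and then substituting $r=t_n+u/\Lambda$, gives
$$\int_{-\Lambda}^\Lambda I_\eta\,d\eta=\frac1n\sum_i\int_{-t_n\Lambda}^{(1-t_n)\Lambda}\frac{2\,du}{c_i(t_n+u/\Lambda)^2+u^2}.$$
For $\operatorname{Re}c\ge\delta$ and $\operatorname{Im}c=\operatorname{Im}z$, both $(c^2+u^2)^{-1}$ and its $c$-derivative are $O((1+u^2)^{-1})$. Also $\mathbb E|c_i(t_n+u/\Lambda)-c_i(t_n)|\le C|u/\Lambda|^{1/2}$.

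So we may replace $c_i(\cdot)$ by $c_i(t_n)$ and integrate over $\mathbb R$, at an expected cost $O(\Lambda^{-1/2})=O(n^{-2})$. The integral then equals $2\pi/c_i(t_n)$. Removing the truncation costs $O(e^{-cn})$. ∎

### 3.4 Excluding outliers

The next lemma is in the spirit of Haagerup and Thorbjørnsen [HT], but it needs information only on one side of the point $w_0$. Write $D(w,r)$ for a disc.

**Lemma 6.** Let $m_n$ be finite positive measures on $\mathbb R$, with Stieltjes transforms $G_n(w)=\int(w-u)^{-1}m_n(du)$. Let $w_0\in\mathbb R$. Let $f_n$ be analytic and uniformly bounded on $D(w_0,r)$, and real on the real axis. Suppose that for every small $\delta>0$,
$$G_n=f_n+O(n^{-2})\quad\text{on the closure of }D_\delta=D\big(w_0+(3+i)\delta,\ \delta/2\big).$$
Then $m_n([w_0-\delta,w_0+\delta])=O(n^{-3/2})$ for all small $\delta$.

*Proof.* Let $q(w)=17\delta^2/((w-w_0-3\delta)^2+\delta^2)$. This function is positive on $\mathbb R$ and at least $1$ on $[w_0-\delta,w_0+\delta]$.

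Let $\mathcal C$ consist of $\partial D_\delta$ and its mirror image in $\mathbb R$, both positively oriented. On $\mathcal C$ we have $|q|\le68/3<e^4$. For small $\delta$ we have $|q|\le e^{-16}$ on the circle $|w-w_0|=r/2$.

Take $\nu=\lfloor\frac18\log n\rfloor$. By the residue theorem,
$$\int q^\nu dm_n=-\frac1{2\pi i}\oint_{\mathcal C}q^\nu G_n
=-\frac1{2\pi i}\oint_{|w-w_0|=r/2}q^\nu f_n+O(e^{4\nu}n^{-2})=O(n^{-3/2}).\qquad∎$$

**Proof of Theorem 1(a).** Suppose that $\Gamma(t)>\gamma(t)$ for some $t\in(0,1)$. Apply Lemma 6 with $w_0=\Gamma(t)$, $f_n=F_n$ and $m_n=n^{-1}\mathbb E\sum_i\delta_{h_i(t)}$. It shows that the expected number of paths within $\delta$ of $\Gamma(t)$ at time $t$ is $O(n^{-1/2})$. This contradicts (2).

By (4), every subsequential limit $\Gamma$ therefore equals $\gamma$, and (2) finishes the proof. ∎

Proposition 5 now holds along the full sequence, with $\Gamma=\gamma$.

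## 4. Fluctuations at one time

**Proposition 7.** Let $t$ be curved and $t_n\to t$. Then $\big(\beta n^{2/3}(h_i(t_n)-\gamma_n(t_n))\big)_{i\ge1}$ converges in law to $\mathcal A(0)$.

*Proof.* Write $e_n=\gamma_n(t_n)$, $\theta=t_n(1-t_n)$, $M=(1-t_n)A+t_nB$, $H=H_{t_n}=M+W$ and $G_M(w)=\operatorname{tr}(w-M)^{-1}$. In limiting formulas, $\theta$ means $t(1-t)$.

**Step 1: the square root.** By Weierstrass preparation, on a fixed neighbourhood of $(\gamma(t),\gamma'(t))$,
$$P_n(z,v)=u_n(z,v)\big[Q_n(z)-(v-c_n(z))^2\big].$$
The functions $u_n,Q_n,c_n$ are analytic, real for real arguments, and convergent. The factor $u_n$ is close to a positive constant. We have $Q_n(e_n)=0$, and (3) gives $Q_n'(e_n)\to2\kappa$.

For real $z$ slightly above $e_n$, take $v_0=c_n(z)$ in (5), and split the integral at $|\eta|=\varepsilon$ for a small fixed $\varepsilon$.

On $|\eta|\ge\varepsilon$, the quantity $|1-P(\gamma(t),\gamma'(t)+i\eta)|$ is bounded by a constant less than $1$. This is because $|\Phi(x,y)|<\Phi(\operatorname{Re}x,\operatorname{Re}y)$ for non-real $x,y$, and $\Phi$ decays as $|\eta|\to\infty$. So this part of the integral extends analytically to a fixed disc about $z=\gamma(t)$. The same holds for the integral of $\log u_n$ over $|\eta|\le\varepsilon$. What remains is
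$$\int_{-\varepsilon}^{\varepsilon}\log(Q_n+\eta^2)\,d\eta=2\pi\sqrt{Q_n}+2\varepsilon\log(Q_n+\varepsilon^2)-4\varepsilon-4\sqrt{Q_n}\arctan\frac{\sqrt{Q_n}}\varepsilon .$$
All terms on the right except the first are analytic in $Q_n$ near $0$.

Consequently $\varphi_n(\zeta)=F_n(e_n+\zeta^2)$ extends from $|\arg\zeta|<\pi/4$ to a fixed disc about $0$. It converges there, and $\varphi_n'(0)\to-\sqrt{2\kappa}$. The maps
$$\omega_n(\zeta)=e_n+\zeta^2-\theta\varphi_n(\zeta)$$
are thus invertible near $0$. Put $w_0=\lim\omega_n(0)$ and $f_n=\varphi_n\circ\omega_n^{-1}$. The $f_n$ are analytic and convergent on a fixed disc about $w_0$, and
$$z_n(w):=w+\theta f_n(w)=e_n+\omega_n^{-1}(w)^2.\tag{6}$$
So on the real axis near $w_0$, the function $z_n$ has minimum $e_n$, attained at $\omega_n(0)$. Moreover
$$f_n''(w_0)\to1/(\kappa\theta^3).\tag{7}$$

Let $\Sigma=\{w_0+\rho e^{i\phi}:0<\rho<r,\ 0<\phi<\pi/5\}$ with $r$ small. For $w$ in a compact subset of $\Sigma$ and $n$ large, $z_n(w)$ lies in a compact subset of $\{\operatorname{Re}z>\gamma(t),\operatorname{Im}z>0\}$, and $F_n(z_n(w))=f_n(w)$.

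**Step 2: the Stieltjes transform of $M$.** We claim that, locally uniformly on $\Sigma$,
$$\mathbb E|G_M-f_n|^2=O(n^{-2}),\qquad\mathbb EG_M=f_n+O(n^{-2}).\tag{8}$$

Let $R=(z-H)^{-1}$ and $g=g_M(z)=\mathbb E[\operatorname{tr}R\mid M]$. Gaussian integration by parts gives
$$(z-\theta g-M)\,\mathbb E[R\mid M]=1+\theta\,\mathbb E[(\operatorname{tr}R-g)R\mid M].$$
Here $\operatorname{Im}(z-\theta g)\ge\operatorname{Im}z$. By the Gaussian Poincaré inequality, $\operatorname{tr}(CR)$ has conditional variance $O(n^{-2})$ for every bounded $M$-measurable matrix $C$. For $\operatorname{Im}z$ bounded below, we obtain the usual estimates
$$\big\|\mathbb E[R\mid M]-(z-\theta g-M)^{-1}\big\|=O(n^{-1}),\qquad g=G_M(z-\theta g)+O(n^{-2}).\tag{9}$$

Take $z=z_n(w)$ and put $\Delta=g-f_n(w)$. Proposition 5 and (F3) give $\mathbb E\Delta=O(n^{-2})$ and $\mathbb E|\Delta|^2=O(n^{-2})$. The second estimate in (9) reads
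$$G_M(w-\theta\Delta)=f_n(w)+\Delta+O(n^{-2}).$$
This gives the first bound in (8). Cauchy's formula then gives the same $L^2$ bound for $G_M'-f_n'$, and for suprema over compact subsets of $\Sigma$. Expanding one order further,
$$G_M-f_n=(1+\theta f_n')\Delta+\theta(G_M'-f_n')\Delta+O(|\Delta|^2+n^{-2}).$$
Taking expectations proves the second bound in (8).

**Step 3: the spectrum of $M$ stays below $w_0$.** For small $\delta$, the closed discs $\overline{D_\delta}$ of Lemma 6 lie in $\Sigma$. Hence, for some small $\delta>0$, with probability tending to one $M$ has no eigenvalue in $[w_0-\delta,w_0+\delta]$.

Suppose that $\lambda_{\max}(M)>w_0+\delta$ with probability bounded below along a subsequence. By Theorem 1(a), Proposition 5 and (F3), we can choose deterministic realizations $M_n$, along a further subsequence, such that:

- $\lambda_{\max}(M_n)\to m\ge w_0+\delta$;
- $\lambda_{\max}(M_n+W)\to\gamma(t)$ in probability;
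- $g_{M_n}\to F$ on a countable dense subset of $\{\operatorname{Re}z>\gamma(t),\operatorname{Im}z>0\}$.

Consider the expected spectral measure of $M_n+W$ at a top unit eigenvector of $M_n$. These measures are tight, and any limit is supported in $(-\infty,\gamma(t)]$. By (9), the Stieltjes transform of a limit equals $1/(z-\theta F(z)-m)$ for $\operatorname{Re}z>\gamma(t)$. It is positive for real $z>\gamma(t)$. Letting $z\downarrow\gamma(t)$ gives $m\le w_0$, a contradiction. Therefore
$$\mathbb P\big(\lambda_{\max}(M)<w_0-\delta\big)\to1.\tag{10}$$

**Step 4: the conditional edge is almost deterministic.** On the event in (10), $G_M-f_n$ is analytic and uniformly bounded on $D(w_0,\delta/2)$. By Step 2, with probability tending to one its modulus is at most $n^{-0.9}$ on the slit $\{w_0+\rho e^{i\pi/8}:\varepsilon\le\rho\le\delta/2\}$.

The harmonic measure of this slit, seen from $w_0$ in the slit disc, tends to $1$ as $\varepsilon\to0$. Fix $\varepsilon$ so that the harmonic measure exceeds $0.9$ on a small disc about $w_0$. The two-constants theorem gives $|G_M-f_n|\le Cn^{-0.81}$ on that disc.

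Let $w_M$ minimize the convex function $w+\theta G_M(w)$ over $w>\lambda_{\max}(M)$, and let $e_M$ be the minimum. By (6) and (7), in probability,
$$w_M\to w_0,\qquad n^{2/3}(e_M-e_n)\to0,\qquad\operatorname{tr}(w_M-M)^{-3}\to(\beta\theta)^{-3}.\tag{11}$$

**Step 5: steepest descent.** This step is classical (compare [CP, R]). Given $M$, the eigenvalues of $H$ are determinantal with kernel [J1]
$$\frac n{(2\pi i)^2\theta}\oint dz\int dw\ \frac{e^{n(w-u')^2/2\theta}\det(w-M)}{e^{n(z-u)^2/2\theta}\det(z-M)}\,\frac1{w-z}.$$
The $z$-contour encloses the spectrum of $M$, and the $w$-contour is a vertical line to its right.

Let $\Psi(w)=(w-e_M)^2/(2\theta)+\operatorname{tr}\log(w-M)$ and $d=w_M-M$. By (10) and (11), the spectrum of $d$ lies in a fixed compact subset of $(0,\infty)$ with probability tending to one. Since $\Psi'(w_M)=\Psi''(w_M)=0$, we have $\Psi'(w)=(w-w_M)^2\operatorname{tr}[d^{-2}(w-M)^{-1}]$. Thus
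$$\frac{\partial}{\partial\rho}\operatorname{Re}\Psi(w_M+\rho e^{i\phi})=\rho^2\operatorname{tr}\frac{d\cos3\phi+\rho\cos2\phi}{d^2\,|d+\rho e^{i\phi}|^2}.$$
This is at most $-c\min(\rho^2,\rho)$ for $\phi=\pm\pi/3$, and at least $c\min(\rho^2,\rho)$ for $\phi=\pm4\pi/5$.

Deform the $w$-contour to the first pair of rays and the $z$-contour to the second. Near $w_M$, modify them so that $\operatorname{Re}(w-w_M)\ge n^{-1/3}$ and $\operatorname{Re}(z-w_M)\le-n^{-1/3}$. Substitute
$$(u,u')=e_M+\frac{(\xi,\xi')}{\beta n^{2/3}},\qquad (z,w)=w_M+\beta\theta n^{-1/3}(\tilde z,\tilde w).$$
By (11), after a conjugation the integrand of the rescaled kernel tends to
$$\frac{e^{\tilde w^3/3-\xi'\tilde w-\tilde z^3/3+\xi\tilde z}}{(2\pi i)^2(\tilde w-\tilde z)}.$$
The bounds on the rays give dominated convergence to the Airy kernel. They also bound the rescaled kernel by $Ce^{-c(\xi+\xi')}$ for $\xi,\xi'$ bounded below.

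So the largest eigenvalues, centered at $e_M$, converge jointly to the Airy points. By (11) we may center at $e_n$ instead. ∎

## 5. Convergence to the Airy line ensemble

We first record a compactness lemma. Let $X^n$ be Gibbs ensembles, increasing in the index $j$, on time intervals that exhaust $\mathbb R$. We consider two cases.

- In the *two-sided case*, we follow all curves $j\in\mathbb Z$.
- In the *one-sided case*, we follow the curves $j\le0$. We then assume that $X_0^n(\tau)$ is tight for each $\tau$, and that $X_1^n$ is absent or tends to $+\infty$ in probability, locally uniformly.

**Lemma 8.** (a) Suppose that for all $S,\varepsilon>0$ there are arbitrarily large $J$ and smooth functions $g_-<g_+$ such that, for large $n$,
$$\mathbb P\big(|X^n_{\pm J}-g_\pm|\le\varepsilon\text{ on }[-S,S]\big)\ge1-\varepsilon.$$
In the one-sided case, require this only for $X^n_{-J}$. Then $X^n$ is tight.

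(b) Suppose that $X^n\to X$, and that for each $\tau$, almost surely $|X_j(\tau)|\to\infty$ as $|j|\to\infty$. Then $X$ is Gibbs.

*Proof.* (a) Condition on the boundary data of the followed curves with $|j|<J$ on $[-S,S]$. On the stated event, replace the floor by $g_--2\varepsilon$ and the ceiling by $g_++2\varepsilon$, and add $j\varepsilon/J$ to both endpoints of curve $j$. In the one-sided case keep the ceiling. Restrict also to the likely event that the endpoints are bounded by a constant and the ceiling exceeds that constant by $1$.

The new endpoints are bounded. They are uniformly separated from each other and from the floor and ceiling. So free bridges satisfy the constraints with probability bounded below, and the modified ensembles form a tight family. By (F2) they can be coupled within $3\varepsilon$ of $X^n$. Since $\varepsilon$ is arbitrary, $X^n$ is tight.

(b) We first prove strict ordering at a fixed time $\tau$. If it fails, then for some $i<j$,
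$$X_{i-1}(\tau)<X_i(\tau)=\dots=X_j(\tau)<X_{j+1}(\tau),$$
where an absent ceiling is $+\infty$. Fix a large constant $C=C(j-i)$. By continuity, this event implies the following open event $O_s$ for some rational $s>0$: on $[\tau-s,\tau+s]$, the floor $X_{i-1}$ stays more than $C\sqrt s$ below all the endpoints $X_l(\tau\pm s)$, $i\le l\le j$, and the ceiling $X_{j+1}$ stays more than $C\sqrt s$ above them.

On $O_s$, the curves $X_i^n,\dots,X_j^n$ are non-colliding bridges conditioned on a further event, which by (F1) has probability at least $1/2$. Without that further conditioning, their values at $\tau$ are the eigenvalues of a matrix plus an independent GUE matrix of variance $s$. If these eigenvalues lie within $\varepsilon$ of each other, so do two diagonal entries. This has probability $O(\varepsilon/\sqrt s)$. The portmanteau theorem now gives $\mathbb P(O_s,\ X_i(\tau)=X_j(\tau))=0$.

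The law of the conditioned bridges depends continuously on boundary data with strictly ordered endpoints. So the resampling identity passes to the limit, as in [CH, Section 3]. It then implies strict ordering at all times. ∎

**Proof of Theorem 1(c).** Apply Proposition 7 at the times $t_n+s_n\tau$, and expand $\gamma_n$ to second order. This shows that $L^n(\tau)+\tau^2\to\mathcal A(0)$ in law for each $\tau$.

By (F3), the centered processes $L_i^n-\mathbb EL_i^n$ have sub-Gaussian increments with variance parameter $2|\tau-\tau'|$. The variables $L_i^n(\tau)-L_i^n(0)$ are tight and have bounded variance, so their means are bounded.

By (F2), the functions $\sum_{i\le j}\mathbb E[L_i^n(\tau)-L_i^n(0)]$ are concave. Being pointwise bounded, they are locally uniformly Lipschitz. Kolmogorov's criterion now gives tightness of $L^n$.

Every limit point is Gibbs by Lemma 8(b). By (F4)(i), it is $\mathcal A$ plus an independent affine function. Its top curve has the same one-point laws as $\mathcal A_1$. Comparing characteristic functions near the origin shows that the affine function vanishes at $\tau=0$ and $\tau=1$, and so identically. ∎

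The next lemma controls the top path on its whole rescaled time interval.

**Lemma 9.** For every $c>0$,
$$\lim_{S\to\infty}\limsup_n\mathbb P\big(L_1^n(\tau)>-c|\tau|\text{ for some }|\tau|\ge S\big)=0.$$

*Proof.* The function $m_n(\tau)=\mathbb E[L_1^n(\tau)-L_1^n(0)]$ is concave and vanishes at $0$. It tends to $-\tau^2$, by Theorem 1(c) and boundedness of the increments in $L^2$. Hence, for large $n$, we have $m_n(\tau)\le-2c|\tau|$ whenever $|\tau|\ge3c$.

By (F3) and chaining, for integers $l$,
$$\mathbb P\big(\|L_1^n-L_1^n(0)-m_n\|_l>c|l|/2\big)\le Ce^{-c'|l|},$$
where the supremum is restricted to the domain of $L_1^n$. Sum over $|l|\ge S-1$ and use the tightness of $L_1^n(0)$. ∎

## 6. The tacnode with $k=0$

By Section 3.1, the common tangent strictly separates the starting points of the two families, and also their end points. Run the two families independently, in the coordinates of Theorem 3. By Theorem 1(c) they converge to the ensemble (1), because $(2\kappa^+)^{1/3}=\lambda^{1/6}\beta$.

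The full system is this independent pair conditioned on $Z_n<0$, where $Z_n=\sup_\tau(X_0^n-X_1^n)$. The supremum runs over the entire time interval. Lemma 9, applied to both families, shows that $Z_n$ converges jointly with the curves to
$$Z=\sup_\tau\big[\mathcal A_1(\tau)+\lambda^{-1/6}\mathcal A_1'(\lambda^{1/3}\tau)\big]-(1+\sqrt\lambda)\sigma.$$
By (F4)(iii), $Z$ has no atom, and
$$\mathbb P(Z<0)=F_{\rm GUE}\big(\lambda^{1/6}(1+\sqrt\lambda)^{2/3}\sigma\big)>0.$$
So the conditioned laws converge to the conditioned ensemble in Theorem 3(b). Call it $T$.

The law of $T$ has bounded density with respect to that of (1). Stationarity and (F4)(ii) therefore give (R) and (Q) with $k=0$. By Lemma 8(b), $T$ is Gibbs.

The model of [FV] is a special case. If all paths of a family go from $a$ to $a$, then $\Phi_n=(N/n)/((x-a)(y-a))$ and $\gamma_n(t)=a+2\sqrt{(N/n)\,t(1-t)}$. After division by $\sqrt n$, their model has $n$ paths based at $-(1+\frac\sigma2n^{-2/3})$ and $\lambda n$ paths based at $\sqrt\lambda(1+\frac\sigma2n^{-2/3})$.

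Thus $t_n=\frac12$, $\kappa^-=4$ and $\kappa^+=4\sqrt\lambda$, and our parameters and coordinates coincide with theirs. Their limit process is therefore the point process of $T$. Once uniqueness in Theorem 2 is proved, this establishes Theorem 3(b) and (c), and (a) for $k=0$.

## 7. The tacnode with general $k$

### 7.1 Uniqueness in Theorem 2

Let $X$ be Gibbs and satisfy (R) and (Q). For large $S$, consider four *corner ensembles*:

- the curves $j\le0$ near time $-S$;
- the curves $j\ge1$ near time $-S$;
- the curves $j\le-k$ near time $S$;
- the curves $j\ge1-k$ near time $S$.

In each corner, recenter time and subtract the tangent line to the relevant parabola, $-\sigma-\tau^2$ or $\sqrt\lambda(\sigma+\tau^2)$. For the two upper corners, also reflect and undo the Brownian scaling in (1). For example, the first corner becomes
$$C_i(\tau)=X_{1-i}(\tau-S)+\sigma+S^2-2S\tau,\qquad i\ge1.$$
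These operations preserve the Gibbs property.

**Claim.** As $S\to\infty$, the corners converge to four independent copies of $\mathcal A$.

By (Q), the curve just above $C_1$ escapes to infinity. By (R) and the one-sided case of Lemma 8, the four corners are jointly tight, and in any limit point each is Gibbs. Each is even Gibbs conditionally on the other three, because before the limit the other corners lie outside the resampled region.

Condition one limiting corner $C$ on an event of positive probability determined by the other three. By (Q), the variables $C_1(\tau)+\tau^2$, $\tau\in\mathbb R$, form a tight family. By (F4)(i), the conditioned ensemble is $\mathcal A$ plus an affine function. By (R), $C_i(\tau)+\tau^2+(3\pi i/2)^{2/3}\to0$ in probability. Comparison with (F4)(ii) shows that the affine function is zero. The conditional law is thus always that of $\mathcal A$, which proves the claim.

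Now let $X'$ be a second Gibbs ensemble satisfying (R) and (Q). Fix $\varepsilon>0$ and make three choices, in this order.

1. By (R), choose $J$ such that at any given time, with probability at least $1-\varepsilon$, all curves with $|j|\ge J$ are within $\varepsilon$ of $p_j$. Require this for each of $X$ and $X'$.
2. Take any sufficiently large $S$. By the claim, the vectors $(X_j(\pm S))_{|j|<J}$ and $(X'_j(\pm S))_{|j|<J}$ can be coupled within $\varepsilon$ with probability at least $1-\varepsilon$.
3. Take any sufficiently large $J'>J$. By (R), in each ensemble the curves $\pm J'$ are within $\varepsilon$ of $p_{\pm J'}$ on $[-S,S]$ with probability at least $1-\varepsilon$.

With probability at least $1-5\varepsilon$, the boundary data of $X$ and $X'$ on the box $\{|j|<J'\}\times[-S,S]$ now differ by at most $2\varepsilon$. By the Gibbs property and (F2), the curves inside the box can then be coupled within $2\varepsilon$. The box is arbitrarily large and $\varepsilon$ is arbitrarily small, so $X$ and $X'$ have the same law. ∎

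### 7.2 Existence and convergence

We show that $X^n$ is tight, and that every limit point is Gibbs and satisfies (R) and (Q). Together with Section 7.1, this proves Theorem 2 and Theorem 3(a). We take $k>0$; for $k<0$, exchange up and down.

**A sandwich.** Let $T^n\to T$ be the system before any end points are moved. Write $b_j$ and $b_j'$ for the increasingly ordered end points before and after the move. Moving $k$ points upward gives $b_j\le b_j'\le b_{j+k}$. By (F2), there is a coupling with a second copy $\tilde T^n$ of $T^n$ such that
$$T_j^n\le X_j^n\le\tilde T_{j+k}^n\tag{12}$$
whenever the indices exist.

The ensemble $T$ satisfies (R), and $p_{j+k}-p_j\to0$ uniformly as $|j|\to\infty$. So Lemma 8 shows that $X^n$ is tight and that every limit point $X$ is Gibbs. The bounds (12) pass to the limit and give (R). They also give (Q) for all indices outside $\{1-k,\dots,0\}$.

The remaining $k$ curves are those that change sides. For them, (12) gives the lower bound in (Q) for $\tau\le0$ and the upper bound for $\tau\ge0$. It remains to bound $X_0$ from above for $\tau\le0$, and $X_{1-k}$ from below for $\tau\ge0$.

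**The curves that change sides.** Fix $\tau_0<0$ and consider the wedge
$$V(\tau)=\Lambda+\tau_0^2-2\tau_0\tau-|\tau-\tau_0|.$$
By (12) and (F2), $X_{-k}^n$ is stochastically dominated by $L_1^n-\sigma$, the top path of the lower family run alone. By Theorem 1(c), Lemma 9 and stationarity,
$$\liminf_n\mathbb P\big(L_1^n-\sigma\le V\text{ everywhere}\big)\ge\mathbb P\Big(\sup_\tau\big(\mathcal A_1(\tau)+|\tau|\big)<\Lambda+\sigma\Big).$$
The right side does not depend on $\tau_0$ and tends to $1$ as $\Lambda\to\infty$. Also, $X_0^n(0)$ is tight and $V(0)\ge\Lambda-\frac14$.

Given $\varepsilon>0$, we can therefore choose $\Lambda$, independent of $\tau_0$, such that for large $n$ the following all hold with probability at least $1-\varepsilon$:

- the floor $X_{-k}^n$ lies below $V$;
- the starting points of the curves $1-k,\dots,0$ lie below $V$;
- the values of these curves at $\tau=0$ lie below $V(0)$.

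On this event, resample these $k$ curves between the initial time and $\tau=0$. By (F2), they are dominated by $k$ non-colliding bridges that start and end on $V$, stay above $V$, and have no ceiling.

Since $V''=-2\delta_{\tau_0}$, the Cameron–Martin formula shows that the heights of these bridges above $V$ are non-colliding Brownian excursions, weighted by $e^{-\sum u_i}$. Here $u_1,\dots,u_k>0$ are the heights at time $\tau_0$. By the one-time law of non-colliding excursions [TW], the vector $u$ has density proportional to
$$\prod_iu_i^2\prod_{i<j}(u_i^2-u_j^2)^2\;e^{-\sum_iu_i}\;e^{-c|u|^2},$$
for some $c>0$ depending on $n$ and $\tau_0$.

The last factor decreases with $|u|$. So $|u|$ is stochastically dominated by its law under the integrable density with $c=0$, which depends only on $k$. Since $V(\tau_0)=\Lambda-\tau_0^2$, the variables $X_0(\tau_0)+\tau_0^2$ are bounded above in probability, uniformly in $\tau_0<0$.

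To pass to unit intervals, take $[\tau,\tau+1]\subset(-\infty,0]$. With high probability, uniformly in $\tau$, the endpoints of the $k$ curves and their floor lie below the chord of the parabola plus a constant. The curves are then dominated by $k$ non-colliding excursions of duration $1$ above that line. The range $\tau\in[-1,0]$ is covered by (12). This proves (Q) for $\tau\le0$.

For $\tau\ge0$, reverse both space and time. By (12) and (F2), the ceiling $X_1^n$ stochastically dominates the bottom path of the upper family run alone. The $k$ curves end at or above the lowest end point of that family. The same argument bounds $X_{1-k}-\sqrt\lambda\,\tau^2$ from below. This proves (Q), and completes the proofs of Theorems 2 and 3. ∎
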